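\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Claim}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Question}[Thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{Countable quotients of compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for the countable abstract quotients of
arbitrary compact groups. In particular, no compact group maps onto a
countably infinite simple group. We also show that every homomorphism
from a Polish group onto a countably infinite simple group is continuous.
\end{abstract}
\maketitle

\section{Introduction} \label{S:intro}
Let $G$ be a compact Hausdorff group. By a {\em quotient\/} of $G$, we
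shall mean the image of $G$ under a homomorphism which need not be
continuous. Such quotients arise naturally in the study of Serre's fixed
point property (FA). By Serre \cite{se} and Bass \cite{ba}, a profinite
group fails to have (FA) precisely when it is the union of a countable
chain of proper subgroups. Saxl, Shelah and Thomas determined when this
happens for a product of finite simple groups.

\begin{Thm}[\cite{sst}] \label{T:sst}
A product $\prod_{n} S_{n}$ of finite simple nonabelian groups is the
union of a countable chain of proper subgroups if and only if infinitely
many pairwise nonisomorphic factors have the same Lie type.
\end{Thm}

Their chain is pulled back from a quotient, namely a linear ultraproduct
of cardinality $2^{\omega}$. A more obvious source of chains would be a
countably infinite quotient. These do occur: the group $\mathbb{Z}_{p}$
of $p$-adic integers maps onto $\mathbb{Q}$. The main known restrictions
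are due to Nikolov and Segal. Here $G^{0}$ is the identity component of
$G$.

\begin{Thm}[\cite{ns2}] \label{T:ns}
Let $G$ be a compact group.
\begin{enumerate}
\item[(1)] Every finitely generated quotient of $G$ is finite.
\item[(2)] If $G/G^{0}$ is topologically finitely generated, then every
countably infinite quotient of $G$ has an infinite virtually abelian
quotient.
\end{enumerate}
\end{Thm}

Related results were obtained by Kramer \cite{kr} for locally compact
groups, and by Le Ma\^{\i}tre and Wesolek \cite{lw} for profinite branch
groups. (Subgroups of countable index which are not required to be normal
are much more plentiful. See Thomas \cite{th} and Monod and Thom
\cite{mt}.) For an arbitrary compact group, Theorem \ref{T:ns}(2) can be
applied to the finitely generated closed subgroups. But this gives no
information about locally finite quotients. For example, it does not
exclude the finitary alternating group on $\mathbb{N}$.

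\begin{Question} \label{Q:main}
What is the structure of a countable quotient of an arbitrary compact
group? Can such a quotient be an infinite simple group?
\end{Question}

Our main result is the following theorem. Recall that a {\em Chernikov
group\/} is a finite extension of a direct product of finitely many
Pr\"ufer groups $\mathbb{Z}(p^{\infty})$.

\begin{Thm} \label{T:main}
Suppose that $Q$ is a countable quotient of a compact group. Then $Q$ has
normal subgroups $D \leqslant R$ such that
\begin{enumerate}
\item[(1)] $D$ is abelian and divisible;
\item[(2)] $R/D$ is a direct product of locally finite $p$-groups, for
finitely many primes $p$; and
\item[(3)] $Q/R$ is a Chernikov group.
\end{enumerate}
In particular, $Q$ is virtually locally soluble; and if $Q$ is simple,
then $Q$ is finite.
\end{Thm}

\begin{Cor} \label{C:target}
The following are equivalent for a countable group $\Gamma$.
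\begin{enumerate}
\item[(1)] Every homomorphism from a compact group into $\Gamma$ has
finite image.
\item[(2)] $\Gamma$ contains no copy of $\mathbb{Q}$, no Pr\"ufer group
and no infinite elementary abelian group.
\end{enumerate}
\end{Cor}

\begin{proof}
Each countable group listed in (2) is a quotient of $\mathbb{Z}_{p}$ or
of $(\mathbb{Z}/p)^{\mathbb{N}}$. Conversely, assume (2) and apply Theorem
\ref{T:main} to an image $Q \leqslant \Gamma$. Then $D = 1$. A locally
finite $p$-group with no infinite elementary abelian subgroup is Chernikov
\cite[Chapter 1]{kw}. So $R$ is Chernikov, and hence so is $Q$. As $Q$
has no Pr\"ufer subgroup, it is finite.
\end{proof}

The countable quotients of a finitely generated profinite group are
virtually abelian, as we shall see in the proof of Proposition
\ref{P:red}. The next result shows that this fails in general, and that
the group $Q/R$ cannot be taken to be finite.

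\begin{Prop} \label{P:example}
Let $\mu$ be the group of roots of unity of $2$-power order in
$\overline{\mathbb{F}}_{3}$, and let $k = \mathbb{F}_{3}(\mu)$. Then
$k \rtimes \mu$ is a quotient of a profinite group.
\end{Prop}

\begin{proof}
Let $B = \mathbb{Z}_{2}^{\mathbb{N}}$. Since $\mu$ is a countable
injective $\mathbb{Z}_{2}$-module, there is a $\mathbb{Z}_{2}$-linear
surjection $\chi : B \to \mu$. If $s \subseteq B$ is finite, then $\chi$
is continuous on the closed submodule generated by $s$, and so agrees on
$s$ with a continuous character $\chi_{s} : B \to \mu$. Let $B$ act via
$\chi_{s}$ on the finite field $k_{s} = \mathbb{F}_{3}(\chi_{s}(B))$. Then
$G = (\prod_{s} k_{s}) \rtimes B$ is profinite. Choose an ultrafilter
$\mathcal{U}$ which contains $\{ s \mid b \in s \}$ for all $b \in B$. The
field $K = \prod_{s} k_{s}/\mathcal{U}$ contains $k$, and each $b \in B$
acts on $K$ as multiplication by $\chi(b)$. So any $k$-linear surjection
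$K \to k$ yields a surjection $G \to k \rtimes \mu$.
\end{proof}

The central step in the proof of Theorem \ref{T:main} uses compactness
only through the following property. A {\em word over $Q$\/} is an element
of the free product of $Q$ with a free group on a set of variables.

\begin{Def} \label{D:H}
Let $I$ be a countable linearly ordered set. A system of equations
$x_{i} = w_{i}$, $i \in I$, is {\em triangular\/} if each $w_{i}$ is a word
over $Q$ in the variables $x_{j}$ with $j > i$. The group $Q$ has
{\em property (H)\/} if every triangular system has a solution in $Q$.
\end{Def}

Infinitely nested equations of this kind go back to Higman \cite{hi}.
Property (H) is a many-variable form of the Higman completeness of Herfort
and Hojka \cite{hh}.

\begin{Thm} \label{T:H}
Suppose that $Q$ is a countable group with property (H).
\begin{enumerate}
\item[(1)] Every chief factor of $Q$ is finite or abelian.
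\item[(2)] If $Q$ is finitely generated, then $Q$ is finite.
\end{enumerate}
\end{Thm}

The proof of Theorem \ref{T:H} is elementary. In particular, it yields a
short proof of Theorem \ref{T:ns}(1) which, unlike the original one, does
not depend on the classification of the finite simple groups. It also
applies well beyond the compact case. Recall that an infinite group is
{\em just infinite\/} if all of its proper quotients are finite.

\begin{Thm} \label{T:auto}
Let $G$ be a completely metrisable or locally compact Hausdorff group.
Suppose that $\Gamma$ is either a countably infinite simple group or a
finitely generated just infinite group. Then every homomorphism from $G$
onto $\Gamma$ has open kernel.
\end{Thm}

Earlier continuity theorems for discrete targets, such as those of Dudley
\cite{du}, Conner and Corson \cite{cc} and Keppeler, M\"oller and Varghese
\cite{kmv}, restrict the torsion and the divisibility in the target.
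Theorem \ref{T:auto} requires surjectivity, but allows $\Gamma$ to contain
any countable group. Similarly, Theorem \ref{T:H} and Lemma \ref{L:H}
show that no nonprincipal ultraproduct of a sequence of groups maps onto
a countably infinite simple group, or onto an infinite finitely generated
group. Images of such ultraproducts were studied by Bergman \cite{be}.

Theorem \ref{T:main} stops short of a list of all the countable quotients,
since we have not determined which $p$-groups occur in $R/D$. In
particular, we cannot answer the following question.

\begin{Question} \label{Q:p}
Is every countable quotient of a pro-$p$ group soluble?
\end{Question}

In Section \ref{S:tri}, we shall establish the basic facts about property
(H) and deduce Theorem \ref{T:auto} from Theorem \ref{T:H}. The two parts
of Theorem \ref{T:H} will be proved in Sections \ref{S:chief} and
\ref{S:fg}. In Section \ref{S:main}, we shall prove Theorem \ref{T:main}.
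That section quotes results which depend on the classification of the
finite simple groups.

We write $X^{n}$ only for Cartesian powers, and multiply tuples
coordinatewise. A {\em word map\/} $Q^{n} \to Q^{m}$ is a map whose
coordinates are given by words over $Q$; thus constants are always
allowed. The normal closure of $Y$ in $X$ is $\langle Y^{X} \rangle$, and
$O_{p}(X)$ is the largest normal $p$-subgroup of $X$. A profinite group is
called finitely generated if it is topologically finitely generated.

\section{Triangular systems} \label{S:tri}
Property (H) passes to quotients, since the constants in a system can be
lifted.

\begin{Lem} \label{L:H}
Let $N \vartriangleleft G$. Then $G/N$ has property (H) in each of the
following cases.
\begin{enumerate}
\item[(a)] $G$ is compact.
\item[(b)] $G$ is locally compact Hausdorff and $N$ is dense.
\item[(c)] $G$ is completely metrisable and $N$ is dense.
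\end{enumerate}
\end{Lem}

\begin{proof}
Finite triangular systems are solved by back substitution. Given an
infinite one over $G/N$, list its equations in any order as
$x_{n} = w_{n}$, $n \in \mathbb{N}$. Use the first $n$ equations to
eliminate $x_{0}, \dots, x_{n-1}$ from $w_{n}$. By triangularity, this
process terminates and never introduces $x_{n}$. The new system is
equivalent to the old one. So we can suppose that $w_{n}$ involves only
variables $x_{j}$ with $j > n$.

We shall lift the constants to $G$. Once this has been done for
$w_{0}, \dots, w_{m-1}$, let $x^{(m)} \in G^{\mathbb{N}}$ be the solution of
the first $m$ lifted equations with $x^{(m)}_{n} = 1$ for $n \geq m$. Any
cluster point of the sequence $x^{(m)}$ solves the whole lifted system.
This proves (a).

In the other cases, the lifts can be chosen arbitrarily close to $1$. For
(b), choose a decreasing sequence of compact neighbourhoods $V_{n}$ of $1$,
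and lifts, such that $w_{n}$ takes values in $V_{n}$ whenever its
variables lie in $V_{n+1}$. Then every $x^{(m)}$ lies in the compact set
$\prod_{n} V_{n}$. For (c), fix a complete metric $d$. Lift the constants
of $w_{m}$ so close to $1$ that $d(x^{(m+1)}_{n}, x^{(m)}_{n}) < 2^{-m}$
for all $n \leq m$. Then the sequence $x^{(m)}$ converges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:auto}]
Let $N$ be the kernel. Its closure $\overline{N}$ has countable index, and
so is open by the Baire category theorem. By Lemma \ref{L:H}, the normal
subgroup $\overline{N}/N$ of $\Gamma$ has property (H). Every nontrivial
normal subgroup of $\Gamma$ is infinite, and is either simple or finitely
generated. Hence Theorem \ref{T:H} implies that $N = \overline{N}$.
\end{proof}

We shall make repeated use of the following diagonal argument.

\begin{Lem} \label{L:diag}
Suppose that $Q$ is countable and has property (H). Let $\mathcal{G}$ be a
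nonempty set of word maps with values in $Q$, in any finite numbers of
variables. Then there exist $U \in \mathcal{G}$ and $q \in Q$ such that
$q$ lies in the image of $U \circ v$ whenever $v$ is a word map with
$U \circ v \in \mathcal{G}$.
\end{Lem}

\begin{proof}
Suppose not. Let $Q = \{ q_{k} \mid k \in \mathbb{N} \}$ and
$U \in \mathcal{G}$. Inductively choose word maps $v_{k}$ such that
$U \circ v_{0} \circ \dots \circ v_{k}$ lies in $\mathcal{G}$ and omits
$q_{k}$. By property (H), there are tuples $z_{k}$ with
$z_{k} = v_{k}(z_{k+1})$ for all $k$. But then $U(z_{0}) \neq q_{k}$ for
all $k$.
\end{proof}

\section{Chief factors} \label{S:chief}
In this section, we shall prove Theorem \ref{T:H}(1). Suppose that the
countable group $Q$ has property (H) and has an infinite nonabelian chief
factor. After factoring out its centraliser, we can suppose that $Q$ has
an infinite minimal normal subgroup $A$ with $C_{Q}(A) = 1$.

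An {\em $A$-word\/} is a word which lies in the normal closure of $A$ in
the relevant free product. All of its values lie in $A$. We begin with a
form of the interpolation argument of Maurer and Rhodes \cite{mr}.

\begin{Lem} \label{L:inter}
If $Y \subseteq Q^{n}$ is finite, then every function $Y \to A$ is given
by an $A$-word.
\end{Lem}

\begin{proof}
Fix $y \in Y$. For $Z \subseteq Y \smallsetminus \{y\}$, let $I(Z)$ be the
set of values at $y$ of the $A$-words which are trivial on $Z$. This is a
normal subgroup of $Q$, and $I(\emptyset) = A$. Suppose that $I(Z) = A$
and $z \in Y \smallsetminus \{y\}$. There is a word $e$ with
$e(z) = 1 \neq e(y)$. Taking commutators with $e$, we see that
$I(Z \cup \{z\})$ contains $[A, e(y)] \neq 1$, and so equals $A$. Thus
$I(Y \smallsetminus \{y\}) = A$ for each $y \in Y$, and the result follows
by taking products.
\end{proof}

Our strategy is to find functions which can be used in triangular systems
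as if they were words, but which are flexible enough to produce a system
with no solution.

\begin{Def} \label{D:pres}
A function $f : Q \to Q$ is {\em presentable\/} if there exist finite
tuples of variables $t_{j}$, a word $w(x,t_{0})$ and word maps
$\gamma_{j}(x,t_{j+1})$, $j \in \mathbb{N}$, such that, for all values of
the variables in $Q$,
\[
t_{j} = \gamma_{j}(x,t_{j+1}) \text{ for all } j
\quad \Longrightarrow \quad w(x,t_{0}) = f(x).
\]
\end{Def}

Word maps $Q \to Q$ are presentable. If $f_{1}, \dots, f_{r}$ are
presentable and $u$ is a word, then $u(f_{1}(x), \dots, f_{r}(x))$ is also
presentable.

\begin{Prop} \label{P:sep}
If $p, p' \in Q$ are distinct, then there exists a presentable function
$f$ with finite image such that $f(p) \neq f(p')$.
\end{Prop}

Before proving Proposition \ref{P:sep}, we shall show that it leads to a
contradiction.

\begin{proof}[Proof of Theorem \ref{T:H}(1)]
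Let $E \subseteq Q$ be finite. Since $A$ is infinite, there exists
$g \in A$ with $E \cap Eg^{-1} = \emptyset$. By Proposition \ref{P:sep},
there is a map $\phi : Q \to Q^{r}$, with presentable coordinates and
finite image, which is injective on $E \cup Eg^{-1}$. By Lemma
\ref{L:inter}, some word $u$ takes the value $g$ on $\phi(E)$ and the value
$1$ on the rest of $\phi(Q)$. The function $f(x) = x \, u(\phi(x))$ is
presentable, and $f(x) \in \{ x, xg \}$ for all $x$. Moreover, $f(x) = xg$
on $E$ and $f(x) = x$ on $Eg^{-1}$. Hence $f$ is finite-to-one and its
image is disjoint from $E$.

Let $Q = \{ q_{k} \mid k \in \mathbb{N} \}$. By the previous paragraph, we
can inductively choose finite-to-one presentable functions $f_{k}$ such
that $f_{0} \circ \dots \circ f_{k}$ omits $q_{k}$. Let $w_{k}$ and
$\gamma_{k,j}$ present $f_{k}$. The system
\[
z_{k} = w_{k}(z_{k+1}, t_{k,0}), \qquad
t_{k,j} = \gamma_{k,j}(z_{k+1}, t_{k,j+1}) \qquad (k, j \in \mathbb{N})
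\]
is triangular for the ordering
$z_{0} < t_{0,0} < t_{0,1} < \dots < z_{1} < t_{1,0} < \cdots$. Any
solution satisfies $z_{k} = f_{k}(z_{k+1})$ for all $k$. But then
$z_{0} \neq q_{k}$ for all $k$, which is impossible.
\end{proof}

It remains to prove Proposition \ref{P:sep}. We shall prescribe the values
of $f$ one point at a time. The difficulty is that prescribing one value
may destroy our freedom at infinitely many other points. To control this,
we shall use property (H) a second time.

A {\em block\/} is a subset of $A$ of the form $w(A^{l})$, where $w$ is a
word. For example, $A$ is a block. A {\em box\/} in $A^{r}$ is a Cartesian
product of $r$ blocks. If each of these blocks contains the set $E$, then
it is called an {\em $E$-box}.

\begin{Lem} \label{L:unavoid}
There exist a word map $U : Q^{n} \to Q$, which is not constant on $A^{n}$,
and an element $q \in Q$ with the following property. If
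$v : Q^{r} \to Q^{n}$ is a word map and $V \subseteq A^{r}$ is a box, then
$U(v(V))$ either is a singleton or contains $q$.
\end{Lem}

\begin{proof}
Let $\mathcal{G}$ consist of the word maps $Q^{n} \to Q$, $n \geq 1$, which
are not constant on $A^{n}$. Let $U$ and $q$ be given by Lemma
\ref{L:diag}. Every box is the image of a power of $A$ under a word map,
so it is enough to consider $V = A^{r}$. Suppose that $U \circ v$ is not
constant on $A^{r}$. By Lemma \ref{L:inter}, there is a map
$\kappa : Q \to A^{r}$, given by $A$-words, such that
$U \circ v \circ \kappa$ is not constant on $A$. Hence
$q \in U(v(\kappa(Q))) \subseteq U(v(A^{r}))$.
\end{proof}

Fix such $U$ and $q$ for the rest of this section.

\begin{Lem} \label{L:deform}
Suppose that $\omega : Q \to Q^{n}$ is given by $A$-words, and let
$p \in Q$. Then there exist a word map $\eta : Q \times Q^{l} \to Q^{n}$
and $b \in A^{l}$ such that
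\[
\eta(x,b) = \omega(x) \quad \text{and} \quad
\eta(x,1) = \eta(p,s) = \omega(p)
\]
for all $x \in Q$ and $s \in Q^{l}$. Furthermore, for each $a \in A^{l}$,
the coordinates of $\eta(x,a)$ are $A$-words in $x$.
\end{Lem}

\begin{proof}
Write each coordinate of $\omega$ as a product of conjugates of elements of
$A$ by words in $x$. Let $b$ list these elements of $A$, and replace them
by distinct variables $s$. This gives a word map $\omega'(x,s)$ with
$\omega'(x,b) = \omega(x)$ and $\omega'(x,1) = 1$. Now let
$\eta(x,s) = \omega(p) \, \omega'(p,s)^{-1} \omega'(x,s)$.
\end{proof}

A {\em condition\/} is a pair $(\theta, E)$, where $E \subseteq A$ is
finite and $\theta : Q \times Q^{r} \to Q^{n}$ is a word map such that the
coordinates of $\theta(x,a)$ are $A$-words in $x$ for each $a \in A^{r}$.
We say that $x \in Q$ {\em admits\/} $y$ under this condition if
$y \in U(\theta(x,V))$ for every $E$-box $V \subseteq A^{r}$.

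\begin{Lem} \label{L:step}
Suppose that $p$ admits $y$ under $(\theta,E)$, and that $y \neq q$. Then
there is a condition $(\theta',E')$, where
$\theta'(x,t) = \theta(x,\gamma(x,t))$ for some word map $\gamma$, such
that
\begin{enumerate}
\item[(a)] $U(\theta'(p,t)) = y$ for every tuple $t$ from $Q$; and
\item[(b)] under $(\theta',E')$, each $x \in Q$ either admits $y$, or else
admits every element which it admitted under $(\theta,E)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Since $A^{r}$ is an $E$-box, there exists
$a = (a_{1}, \dots, a_{r}) \in A^{r}$ with $U(\theta(p,a)) = y$. Apply
Lemma \ref{L:deform} to $\omega(x) = \theta(x,a)$, and let
$h = U \circ \eta$. Then
\[
h(x,b) = U(\theta(x,a)) \quad \text{and} \quad h(x,1) = h(p,s) = y.
\]
For each $1 \leq i \leq r$ and $e \in E$, choose an $A$-word $u_{i,e}$ with
$u_{i,e}(y) = 1$ and $u_{i,e}(q) = a_{i}^{-1}e$. Let $t$ consist of
pairwise disjoint $l$-tuples of variables $s_{i,e}$, and define the
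coordinates of $\gamma$ by
\[
\gamma^{i}(x,t) = a_{i} \prod_{e \in E} u_{i,e} \bigl( h(x,s_{i,e}) \bigr).
\]
Let $E'$ consist of $1$ and the coordinates of $b$. Each $\gamma^{i}$ is an
$A$-word, and so $(\theta',E')$ is a condition. Also $\gamma(p,t) = a$ for
all $t$, which proves (a).

Now let $x \in Q$ and let $V'$ be any $E'$-box. First suppose that
$U(\theta(x,a)) = y$. Since $1 \in V'$ and $\gamma(x,1) = a$, we have that
$y \in U(\theta'(x,V'))$. Thus $x$ admits $y$.

Next suppose that $U(\theta(x,a)) \neq y$. Then $h(x,b) \neq h(x,1)$. So by
Lemma \ref{L:unavoid}, as $s_{i,e}$ ranges over its factor of $V'$, the
element $h(x,s_{i,e})$ takes the value $q$ as well as the value $y$. The
tuples $s_{i,e}$ vary independently. It follows that each block
$\gamma^{i}(x,V')$ contains $E$, and that $\gamma(x,V')$ is the product of
these blocks. Thus $\gamma(x,V')$ is an $E$-box, and so $x$ admits
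everything that it admitted before.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sep}]
Choose $c, c' \in A^{n}$ such that $y = U(c)$ and $y' = U(c')$ are
distinct. If $U(A^{n})$ is infinite, then we also require that
$y, y' \neq q$. By Lemma \ref{L:inter}, there is a map $\omega$, given by
$A$-words, with $\omega(p) = c$ and $\omega(p') = c'$. If $U(A^{n})$ is
finite, then we can take $f = U \circ \omega$.

Otherwise, apply Lemma \ref{L:deform} to $\omega$ and $p$. Let
$\theta_{0} = \eta$, and let $E_{0}$ consist of $1$ and the coordinates of
$b$. Under $(\theta_{0},E_{0})$, every element admits $y$, and $p'$ admits
$y'$. Also $U(\theta_{0}(p,s)) = y$ for all $s$.

List $Q$ without repetitions as $p_{0} = p', p_{1}, p_{2}, \dots$. We shall
define conditions $(\theta_{j},E_{j})$ under which every element admits $y$
or $y'$. At stage $j$, let $f(p_{j}) \in \{ y, y' \}$ be admitted by
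$p_{j}$, taking $f(p_{0}) = y'$. Apply Lemma \ref{L:step} to $p_{j}$ and
$f(p_{j})$ to obtain $E_{j+1}$ and
$\theta_{j+1}(x,t) = \theta_{j}(x,\gamma_{j}(x,t))$. By \ref{L:step}(b), the
induction can be continued.

If $x = p_{k}$ and $t_{j} = \gamma_{j}(x,t_{j+1})$ for all $j$, then
\[
U(\theta_{0}(x,t_{0})) = U(\theta_{k+1}(x,t_{k+1})) = f(x).
\]
So $f$ is presentable. Finally, $f(p) = y$ and $f(p') = y'$.
\end{proof}

\section{Finitely generated groups} \label{S:fg}
In this section, we shall prove Theorem \ref{T:H}(2). Every infinite
finitely generated group has a just infinite quotient. So suppose that $Q$
is finitely generated, just infinite and has property (H).

\smallskip
\noindent
{\em Case 1.} Suppose that $Q$ has a nontrivial abelian normal subgroup.
Then $Q$ has a normal subgroup $M \cong \mathbb{Z}^{d}$ of finite index
$n$, where $d \geq 1$. Let $M_{2} < M$ be the subgroup of squares. Let
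$\mathcal{G}$ consist of the word maps $Q \to Q$ which are injective on
$M$. Given $U \in \mathcal{G}$ and $q \in Q$, choose $a \in M$ with
$q \notin U(aM_{2})$. The map $v(x) = ax^{2n}$ sends $Q$ into $aM_{2}$ and
is injective on $M$. Thus $U \circ v$ lies in $\mathcal{G}$ and omits $q$.
This contradicts Lemma \ref{L:diag}.

\smallskip
\noindent
{\em Case 2.} Suppose that $Q$ has no nontrivial abelian normal subgroup.
If $1 \neq R \vartriangleleft Q$, then $R \cap C_{Q}(R) = 1$, and hence
$C_{Q}(R) = 1$. By Theorem \ref{T:H}(1), $Q$ has no minimal normal subgroup,
and so $Q$ is residually finite. Give $Q$ the profinite topology. This is
Hausdorff, and word maps are continuous.

We define an increasing sequence of sets $\mathcal{D}_{\alpha}$ of word maps
with values in $Q$, indexed by the ordinals. Let $\mathcal{D}_{0}$ consist
of the constant maps. For $\alpha > 0$, put $U \in \mathcal{D}_{\alpha}$ if
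the following holds.
\begin{enumerate}
\item[(\dag)] Every nonempty open subset of the domain of $U$ has a nonempty
open subset $O'$ such that
$U \circ v \in \bigcup_{\beta < \alpha} \mathcal{D}_{\beta}$ for every word
map $v$ with image in $O'$.
\end{enumerate}
Suppose that $U, U_{1}, \dots, U_{d}$ have the same domain, and that $U(x)$
is determined by $(U_{1}(x), \dots, U_{d}(x))$. If each
$U_{i} \in \mathcal{D}_{\alpha}$, then $U \in \mathcal{D}_{\alpha}$. This
follows by induction on $\alpha$: shrink the given open set once for each
$U_{i}$, and apply the inductive hypothesis to $U \circ v$ and the
$U_{i} \circ v$.

\begin{Claim} \label{C:id}
The identity map of $Q$ lies in no $\mathcal{D}_{\alpha}$.
\end{Claim}

\begin{proof}
Otherwise, let $\alpha > 0$ be least such that it lies in
$\mathcal{D}_{\alpha}$. A set $O'$ given by (\dag) contains a coset $bR$ of
a normal subgroup $R = \langle c_{1}, \dots, c_{d} \rangle$ of finite index.
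So the maps $U_{i}(x) = b x^{-1} c_{i} x$ all lie in $\mathcal{D}_{\beta}$
for some $\beta < \alpha$. Since $C_{Q}(R) = 1$, their values determine
$x$. Hence the identity map lies in $\mathcal{D}_{\beta}$, which is a
contradiction.
\end{proof}

Thus the set $\mathcal{G}$ of word maps into $Q$ which lie in no
$\mathcal{D}_{\alpha}$ is nonempty. Let $U \in \mathcal{G}$ and $q \in Q$.
The sequence $\mathcal{D}_{\alpha}$ is eventually constant. So there is a
nonempty open set $O$ such that each nonempty open $O' \subseteq O$
contains the image of a word map $v$ with $U \circ v \in \mathcal{G}$. In
particular, $U$ is not constant on $O$, and so we can take
$O' = O \smallsetminus U^{-1}(q)$. Then $U \circ v$ omits $q$, which again
contradicts Lemma \ref{L:diag}. This finishes the proof of Theorem
\ref{T:H}.

\section{The proof of Theorem \ref{T:main}} \label{S:main}
We shall first reduce to a class of locally finite groups. We shall then
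deal in turn with their nonabelian chief factors, their locally soluble
normal subgroups and their Hirsch--Plotkin radicals.

\subsection{Locally finite quotients} \label{SS:red}
Besides Theorem \ref{T:ns}(2), we shall use the following results of
Nikolov and Segal.

\begin{Thm}[\cite{ns1,ns2}] \label{T:ns2}
Let $K$ be a profinite group which is topologically generated by
$g_{1}, \dots, g_{r}$.
\begin{enumerate}
\item[(a)] Every subgroup of finite index in $K$ is open.
\item[(b)] The abstract commutator subgroup $[K,K]$ is closed, and is
abstractly generated by the elements $[x,g_{i}^{\pm 1}]$, where $x \in K$
and $1 \leq i \leq r$.
\end{enumerate}
\end{Thm}

Part (b) is the profinite form of the main theorem of \cite{ns2}: when $K$
is finite, every element of $[K,K]$ is a product of such commutators, whose
number is bounded in terms of $r$.

\begin{Def} \label{D:tame}
A countable discrete group $L$ is {\em tame\/} if there exist a profinite
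group $P$ and a surjective homomorphism $\pi : P \to L$ which is continuous
on each finitely generated closed subgroup of $P$.
\end{Def}

Tame groups are locally finite and have property (H). Their quotients are
tame.

\begin{Prop} \label{P:red}
If $Q$ is a countable quotient of a compact group, then $Q$ has a divisible
abelian normal subgroup $D$ such that $Q/D$ is tame.
\end{Prop}

\begin{proof}
Let $\pi : G \to Q$ be a surjection with kernel $N$, where $G$ is compact.
By \cite[Theorems 9.24 and 9.41]{hm}, $G = G^{0}P$ for some profinite
subgroup $P$; and $G^{0} = ZS$, where $Z$ is the identity component of the
centre of $G^{0}$ and $S$ is a quotient of a product of compact simply
connected almost simple Lie groups. Such a product has no nontrivial
countable quotient \cite[Proposition 6.14]{kr}. Hence $Q = \pi(Z)\pi(P)$,
and $\pi(Z)$ is a divisible abelian normal subgroup of $Q$.

Let $\mathcal{C}$ be the set of closed procyclic subgroups $C \leqslant P$
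such that $N \cap C$ is dense in $C$. If $C \in \mathcal{C}$, then $\pi(C)$
is divisible, since the $n$th powers form an open subgroup of $C$. We claim
that $C$ is topologically generated by a finite subset of $N \cap C$. Regard
$C$ as a quotient ring of $\widehat{\mathbb{Z}}$. If the claim fails, then
$N \cap C$ lies in a maximal ideal. This ideal is dense, so its residue
field is a nonprincipal ultraproduct of the fields $\mathbb{F}_{p}$. But
such a field is uncountable, while $C/(N \cap C)$ is countable.

If $C_{1}, C_{2} \in \mathcal{C}$, then the claim and Theorem \ref{T:ns2}(b),
applied to the closed subgroup which they generate, show that
$[C_{1},C_{2}] \leqslant N$. Also if $h_{1}, \dots, h_{r} \in N$
topologically generate $C \in \mathcal{C}$, then
$Z_{0} = [Z,h_{1}] \cdots [Z,h_{r}]$ is a closed $C$-invariant subgroup of
$Z$ which lies in $N$. Each $h_{i}$ acts trivially on $Z/Z_{0}$, and so
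$[Z,C] \leqslant N$. Hence $\pi(Z)$ and the groups $\pi(C)$,
$C \in \mathcal{C}$, generate a divisible abelian normal subgroup $D$ of $Q$.

Consider the surjection $\bar{\pi} : P \to Q/D$. If $C \leqslant P$ is any
closed procyclic subgroup, then the closure of $N \cap C$ lies in
$\mathcal{C}$ and has countable, hence finite, index in $C$. So
$\bar{\pi}(C)$ is finite. Now let $K \leqslant P$ be a finitely generated
closed subgroup, and suppose that $\bar{\pi}(K)$ is infinite. By Theorems
\ref{T:ns}(2) and \ref{T:ns2}(a), $K$ has an open subgroup $K_{1}$ such that
$\bar{\pi}(K_{1})$ has an infinite abelian quotient. But by Theorem
\ref{T:ns2}(b), $K_{1}$ is the product of $[K_{1},K_{1}]$ and finitely many
procyclic groups, which is a contradiction. So $\bar{\pi}(K)$ is finite,
and $\bar{\pi}$ is continuous on $K$ by Theorem \ref{T:ns2}(a).
\end{proof}

From now on, $L$ denotes a tame group, and $\pi : P \to L$ is as in
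Definition \ref{D:tame}. The next two lemmas are all that we shall need to
know about $P$.

\begin{Lem} \label{L:limit}
For $k < n$, let $f_{k,n} : L^{m} \to L^{m}$ be a word map whose constants
lie in a finite set depending only on $k$. Then there exist
$z_{k} \in L^{m}$, $k \in \mathbb{N}$, such that for each $r$, there are
infinitely many $n$ with $z_{k} = f_{k,n}(z_{k+1})$ for all $k \leq r$.
\end{Lem}

\begin{proof}
Write $f_{k,n}(z) = w_{k,n}(\pi(a_{k}),z)$, where $a_{k}$ is a tuple from $P$
and $w_{k,n}$ is an $m$-tuple from a free group of finite rank depending
only on $k$. Fix a nonprincipal ultrafilter $\mathcal{U}$ on $\mathbb{N}$,
and let $w_{k}$ be the $\mathcal{U}$-limit of the $w_{k,n}$ in the profinite
completion. Evaluation of $w_{k}$ is a continuous operation on $P$. So by
compactness, there exist $g_{k} \in P^{m}$ with
$g_{k} = w_{k}(a_{k},g_{k+1})$ for all $k$. Since $\pi$ is continuous on the
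closed subgroup generated by $a_{k}$ and $g_{k+1}$, we have that
$\pi(g_{k}) = f_{k,n}(\pi(g_{k+1}))$ for $\mathcal{U}$-almost all $n$.
\end{proof}

\begin{Lem} \label{L:sylow}
Let $Y \leqslant L$ and let $p$ be a prime. Then $Y$ has a finite
$p$-subgroup $F$ such that any two finite $p$-subgroups of $Y$ which contain
$F$ generate a $p$-group.
\end{Lem}

\begin{proof}
Let $S$ be a maximal $p$-subgroup of $L$, and write $S$ as the union of
finite subgroups $1 = S_{0} \leqslant S_{1} \leqslant \cdots$. We construct
finitely generated closed pro-$p$ subgroups
$1 = K_{0} \leqslant K_{1} \leqslant \cdots$ of $P$ with
$\pi(K_{n}) = S_{n}$. Given $K_{n}$, adjoin preimages of the elements of
$S_{n+1}$ to obtain a finitely generated closed subgroup $K$, which maps
continuously onto $S_{n+1}$. A Sylow $p$-subgroup of $K$ containing $K_{n}$
also maps onto $S_{n+1}$, and we choose $K_{n+1}$ inside it.

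Now $\bigcup_{n} K_{n}$ lies in a Sylow $p$-subgroup of $P$. The image of
this Sylow subgroup is a $p$-group, and so equals $S$. It follows that the
maximal $p$-subgroups of $L$ are conjugate, and hence there are only
countably many of them.

If the lemma fails, then there is a binary tree of finite $p$-subgroups of
$Y$ in which the two successors of each node contain that node and do not
generate a $p$-group. The unions along the $2^{\omega}$ branches lie in
distinct maximal $p$-subgroups of $L$, which is a contradiction.
\end{proof}

This tree argument, and the way in which we shall apply it in Lemma
\ref{L:chern}, are familiar from the Sylow theory of locally finite groups.
(For example, see Hartley \cite{ha}.)

\subsection{Nonabelian chief factors} \label{SS:nonab}
In this subsection, we shall prove the following result.

\begin{Prop} \label{P:sol}
$L$ has a locally soluble normal subgroup of finite index.
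\end{Prop}

Let $X$ be a finite group. Its {\em nonsoluble length\/} $\lambda(X)$ is the
least number of nonsoluble factors in a normal series whose factors are
either soluble or direct products of simple nonabelian groups. (See
\cite{ks}.) The function $\lambda$ is subadditive on extensions, and its
value on a subdirect product is the maximum of its values on the factors.
If $X$ has a nonabelian minimal normal subgroup $A$ with $C_{X}(A) = 1$,
then $\lambda(X) = \lambda(X/A) + 1$.

Let $\nu(X)$ be the maximum of $\lambda(X)$ and the orders of the nonabelian
composition factors of $X$. Then $\nu$ does not increase on passing to
quotients. A subgroup of a product of groups of order at most $n$ has
nonsoluble length at most $n$. It follows that if $Y \leqslant X$ and
$M \vartriangleleft X$, then
\begin{equation} \label{E:nu}
\nu(Y) \leq \nu(X)^{2} \quad \text{and} \quad \nu(X) \leq \nu(M) + [X:M].
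\end{equation}

We shall use two results on the generation of finite groups. By Gasch\"utz
\cite{ga}, if $X$ is 2-generated, then every generating pair of a quotient
of $X$ lifts to a generating pair of $X$. By Lucchini and Menegazzo
\cite{lm}, if $X$ has a unique minimal normal subgroup $A$ and $X/A$ is
2-generated, then $X$ is 2-generated.

\begin{Lem} \label{L:coset}
If $X$ is finite and $M \vartriangleleft X$, then every coset of $M^{2}$ in
$X^{2}$ contains a pair $z$ with $\nu(\langle z \rangle) \geq \nu(M)$.
\end{Lem}

\begin{proof}
Suppose that $A \vartriangleleft X$ is a direct product of simple nonabelian
groups, and let $z \in X^{2}$. Let $A_{0}$ be the product of the factors in
one $\langle z \rangle$-orbit, and let $Y = A_{0} \langle z \rangle$. The two
results just quoted yield the following statement.
\begin{enumerate}
\item[(\ddag)] Some pair in $zA_{0}^{2}$ generates $Y$ modulo $C_{Y}(A_{0})$.
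\end{enumerate}
Let $T$ be a nonabelian composition factor of $M$. After passing to a
quotient of $X$, we can take $A \leqslant M$ to be a power of $T$. By
(\ddag), the given coset contains a pair $z$ such that $T$ is a composition
factor of $\langle z \rangle$.

It remains to show that if $\lambda(M) \geq l$, then the coset contains a
pair $z$ with $\lambda(\langle z \rangle) \geq l$. We argue by induction on
$l$, and can suppose that $l \geq 1$. Factor out the soluble radical of $M$,
let $A$ be the socle of $M$, and then factor out $C_{X}(A)$. This does not
change $\lambda(M)$. By induction, the coset contains a pair $z$ with
$\lambda(\langle z \rangle A/A) \geq l-1$. Outer automorphism groups of
finite simple groups are soluble, and so $X/A$ permutes the simple factors
of $A$ with soluble kernel. Hence $\langle z \rangle$ induces a group of
nonsoluble length at least $l-1$ on one of its orbits. For this orbit,
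$\lambda(Y/C_{Y}(A_{0})) \geq l$. Now apply (\ddag).
\end{proof}

\begin{Lem} \label{L:bounded}
The function $\nu$ is bounded on the finite quotients of $L$.
\end{Lem}

\begin{proof}
Suppose not. After passing to a quotient, we can suppose that $L$ is
residually finite. Since $L$ is locally finite, $\nu$ is unbounded on its
finite subgroups; and so by Lemma \ref{L:coset}, on its 2-generator
subgroups. For word maps $f, f'$ and $R \vartriangleleft L$, write
$f \equiv_{R} f'$ if they induce the same map modulo $R$.

\begin{Claim} \label{C:adjust}
Let $f : L^{2} \to L^{2}$ be a word map with constants in a finite subgroup
$B$. Let $R \vartriangleleft L$ have finite index, and let
$s \in \mathbb{N}$. If $t \in L^{2}$ and $\nu(\langle t \rangle)$ is
sufficiently large, then there is a word map $f' \equiv_{R} f$, with
constants in $B$, such that $\nu(\langle f'(t) \rangle) \geq s$.
\end{Claim}

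\begin{proof}[Proof of Claim]
Let $W$ be the set of words in $B * F_{2}$ all of whose values lie in $R$.
This is a normal subgroup of some finite index $i$. Evaluation at $t$ maps
$W$ onto a normal subgroup $M$ of $X = \langle B, t \rangle$ of index at most
$i$. By \eqref{E:nu}, $\nu(M) \geq \nu(\langle t \rangle)^{1/2} - i$. Apply
Lemma \ref{L:coset} to the coset $f(t)M^{2}$, and multiply $f$ by a
corresponding element of $W^{2}$.
\end{proof}

Let $L^{2} = \{ q_{n} \mid n \in \mathbb{N} \}$ and $R_{0} = L$. Suppose that
we have defined a normal subgroup $R_{n}$ of finite index and, for $k < n$,
word maps $f_{k,n} : L^{2} \to L^{2}$ with constants in finite subgroups
$B_{k}$. Applying Claim \ref{C:adjust} $n$ times, we find a pair $t$ and word
maps $f_{k,n+1} \equiv_{R_{n}} f_{k,n}$, with constants in $B_{k}$, such that
\[
u_{n} = f_{0,n+1} \circ \dots \circ f_{n-1,n+1}(t)
\]
satisfies $\nu(\langle u_{n} \rangle) > \nu(\langle q_{n} \rangle)$. In
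particular, $u_{n} \neq q_{n}$. Let $f_{n,n+1}$ be the constant map with
value $t$, and let $B_{n} = \langle t \rangle$. Choose a normal subgroup
$R_{n+1} \leqslant R_{n}$ of finite index, modulo which $u_{n}$ and $q_{n}$
remain distinct.

For every $j > n$, the map $f_{0,j} \circ \dots \circ f_{n,j}$ is constantly
equal to $u_{n}$ modulo $R_{n+1}$. So the pair $z_{0}$ given by Lemma
\ref{L:limit} differs from every $q_{n}$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:sol}]
Let $C_{i}$, $i \in I$, be the distinct centralisers of the nonabelian chief
factors of $L$. By Theorem \ref{T:H}(1), each $S_{i} = L/C_{i}$ is finite.
Its socle $A_{i}$ is a nonabelian minimal normal subgroup with trivial
centraliser.

Suppose that $I$ is infinite. By Lemma \ref{L:bounded}, there is a least $l$
such that $J = \{ i \mid \lambda(S_{i}) = l \}$ is infinite. Let $L_{0}$ be
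the intersection of the finitely many $C_{i}$ with $\lambda(S_{i}) < l$. If
$i \in J$, then $L_{0}$ centralises every nonabelian chief factor of
$S_{i}/A_{i}$, and so its image in this group is soluble. Let $B$ consist of
the elements of $L_{0}$ which map into $A_{i}$ for all $i \in J$. Then
$L_{0}/B$ is locally finite and residually soluble, and hence is locally
soluble. For all but finitely many $i \in J$, the image of $L_{0}$ in $S_{i}$
contains $A_{i}$, and so $B$ maps onto $A_{i}$.

Now project onto a simple factor of $A_{i}$. By Lemma \ref{L:bounded}, we
obtain surjections $\psi_{i} : B \to T$ onto a fixed finite simple nonabelian
group $T$, for infinitely many $i$. Their kernels are distinct, since the
core of $\ker \psi_{i}$ in $L$ is $B \cap C_{i}$, and $C_{i}$ is the
centraliser of $B/(B \cap C_{i})$. Let $\psi : B \to T$ be the pointwise
limit of the $\psi_{i}$ along a nonprincipal ultrafilter, and let
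$Y = \ker \psi$. Since $Y$ is normal of finite index in $B$, we have that
$\psi_{i}(Y) = T$ for all but finitely many $i$.

Let $p$ be a prime dividing $|T|$, and let $F \leqslant Y$ be given by Lemma
\ref{L:sylow}. There exists $i$ with $\psi_{i}(F) = 1$ and
$\psi_{i}(Y) = T$. Choose a finite group $F \leqslant X \leqslant Y$ with
$\psi_{i}(X) = T$, and a Sylow $p$-subgroup $S \geqslant F$ of $X$. By the
Frattini argument, $N_{X}(S \cap \ker \psi_{i})$ maps onto $T$. So it
contains an element $g$ with $S^{g} \neq S$. But then $S$ and $S^{g}$ both
contain $F$, and do not generate a $p$-group. This contradiction shows that
$I$ is finite.

Thus $C = \bigcap_{i \in I} C_{i}$ has finite index. Suppose that $C$ has a
nontrivial finite perfect subgroup $X$. Choose $M \vartriangleleft L$ maximal
subject to $X \not\leqslant M$. Then $\langle X^{L} \rangle M/M$ is a
nonabelian chief factor which lies in $CM/M$ and is centralised by $C$. This
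is impossible, and so $C$ is locally soluble.
\end{proof}

\subsection{Locally soluble normal subgroups} \label{SS:sol}
In this subsection, we shall prove the following result.

\begin{Prop} \label{P:rad}
If $C$ is a nontrivial locally soluble normal subgroup of $L$, then
$O_{p}(C) \neq 1$ for some prime $p$.
\end{Prop}

If this fails, we shall build an infinite tower of 2-generator subgroups of
$C$. To control the number of generators, we use the following condition on
a finite soluble group $H$. Here $Z^{1}(H,W)$ is the group of cocycles and
$W^{H}$ is the group of fixed points.
\begin{enumerate}
\item[($*$)] $|Z^{1}(H,W)| \, |W^{H}| \leq |W|^{2}$ for every finite
$H$-module $W$.
\end{enumerate}
By left exactness, it is enough to check ($*$) for irreducible modules. It
holds for cyclic groups and passes to quotients.

Condition ($*$) implies that $H$ is 2-generated. To see this, let $W$ be a
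minimal normal subgroup. By induction, $H/W$ has a generating pair. If none
of its $|W|^{2}$ lifts generates $H$, then they generate $|W|^{2}$ distinct
complements to $W$. Each complement is the zero set of a nonzero cocycle
$H \to W$, and this contradicts ($*$).

We say that $M$ {\em acts nilpotently\/} on $N$ if $[N,M,\dots,M] = 1$ for
some number of repetitions of $M$. In this case, $M$ is subnormal in $NM$.

\begin{Lem} \label{L:tower}
Let $X = N \rtimes H$ be a finite soluble group, and let $M$ be a minimal
normal subgroup of $H$. Suppose that $M$ acts nilpotently on every proper
$H$-invariant subgroup of $N$, but not on $N$. Then $[N,M] = N$; and if $H$
satisfies ($*$), then so does $X$.
\end{Lem}

\begin{proof}
The first statement is clear. Let $M$ be a $p$-group, and let $W$ be an
irreducible $X$-module. Let $\Delta$ be the group of cocycles $X \to W$ which
vanish on $H$, so that $|Z^{1}(X,W)| \leq |Z^{1}(H,W)| \, |\Delta|$. We shall
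use the standard fact that the first cohomology of an irreducible module
vanishes if some abelian normal subgroup acts nontrivially.

\smallskip
\noindent
{\em Case 1.} Suppose that $N$ acts nontrivially on $W$. Let $K = C_{X}(W)$
and $\delta \in \Delta$. Suppose that $\delta$ does not vanish on $K$. Then
$\delta(K) = W$, and so the zero set $Y$ of $\delta$ is a proper subgroup
with $YK = X$. Since $Y = (Y \cap N)H$, the group $M$ is subnormal in $Y$. So
the image of $M$ lies in $O_{p}(X/K)$. As $N = [N,M]$, this forces
$N \leqslant K$, which is a contradiction. Thus $\delta$ is a cocycle of
$X/K$. Since $H^{1}(X/K,W) = 0$, it is the coboundary of an element of
$W^{H}$. Hence $|\Delta| \leq |W^{H}|$. Also $W^{X} = 0$, and ($*$) follows.

\smallskip
\noindent
{\em Case 2.} Suppose that $N$ acts trivially on $W$. Then $W^{X} = W^{H}$
and $\Delta \cong \operatorname{Hom}_{H}(N,W)$. We can suppose that
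$\Delta \neq 0$. Then $[W,M] = W$, and so $W^{H} = 0$ and
$|Z^{1}(H,W)| = |W|$. No proper $H$-invariant subgroup of $N$ maps
equivariantly onto $W$. Hence all nonzero elements of
$\operatorname{Hom}_{H}(N,W)$ have the same kernel. Thus
$|\Delta| = |\operatorname{End}_{H}(W)| \leq |W|$, and again ($*$) follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:rad}]
Suppose that $O_{p}(C) = 1$ for all $p$. Then $C$ contains no nontrivial
abelian normal subgroup of $L$. By Theorem \ref{T:H}(1), it also contains no
minimal normal subgroup of $L$. We shall define finite groups
$H_{k} \leqslant C$ satisfying ($*$), minimal normal subgroups $M_{k}$ of
$H_{k}$, and normal subgroups $R_{k} \geqslant M_{k}$ of $L$. Let $R_{0} = C$,
and let $H_{0} = M_{0}$ have prime order.

Suppose that these have been defined for $k$, and that $M_{k}$ is a
$p$-group. Choose a nontrivial normal subgroup
$R_{k+1} \leqslant \langle M_{k}^{L} \rangle$ of $L$ with
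$R_{k+1} \cap H_{k}$ as small as possible. This intersection is trivial,
since otherwise its normal closure would be a minimal normal subgroup of $L$.

Suppose that $M_{k}$ acts nilpotently on every finite $H_{k}$-invariant
subgroup of $R_{k+1}$. Then $[R_{k+1},M_{k}]$ is a normal $p$-subgroup of
$R_{k+1}$, and so is trivial. Hence $\langle M_{k}^{L} \rangle$ centralises
$R_{k+1}$, and so $R_{k+1}$ is abelian, which is a contradiction. Thus we can
choose a minimal finite $H_{k}$-invariant subgroup
$N_{k+1} \leqslant R_{k+1}$ on which $M_{k}$ does not act nilpotently. Let
$H_{k+1} = N_{k+1} \rtimes H_{k}$, and choose $M_{k+1} \leqslant N_{k+1}$. By
Lemma \ref{L:tower}, $H_{k+1}$ satisfies ($*$) and
$N_{k+1} = [N_{k+1},M_{k}]$.

By the theorem of Gasch\"utz, there are generating pairs $a_{k}$ of $H_{k}$
with $a_{k+1} \in a_{k}N_{k+1}^{2}$. Let $k < n$. Then
$N_{k+1}, \dots, N_{n} \leqslant \langle M_{k}^{H_{n}} \rangle$. So each
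coordinate of $a_{k}^{-1}a_{n}$ is a product of conjugates of elements of
$M_{k}$ by words in $a_{n}$. Hence there is a word map
$f_{k,n} : L^{2} \to L^{2}$, with constants in $H_{k}$, such that
\[
f_{k,n}(a_{n}) = a_{n} \quad \text{and} \quad
f_{k,n}(z) \equiv a_{k} \equiv a_{n} \pmod{R_{k}}
\quad \text{for all } z \in L^{2}.
\]
Let the $z_{k}$ be given by Lemma \ref{L:limit}. For each $r \geq 1$, choose
$n > r$ with $z_{k} = f_{k,n}(z_{k+1})$ for all $k \leq r$. Then
$z_{r} \equiv a_{n}$ modulo $R_{r}$, and hence $z_{0} \equiv a_{n}$ modulo
$R_{r}$. Since $H_{r-1} \cap R_{r} = 1$, it follows that
$|\langle z_{0} \rangle| \geq |H_{r-1}|$. As $r$ is arbitrary, this
contradicts the local finiteness of $L$.
\end{proof}

\subsection{Conclusion} \label{SS:conc}
Let $\rho(L)$ be the Hirsch--Plotkin radical of $L$, that is, its largest
locally nilpotent normal subgroup. It is the restricted direct product of
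the groups $O_{p}(L)$. We shall use the following facts, which can be found
in \cite[Chapter 1]{kw}. The class of Chernikov groups is closed under
subgroups and extensions. It contains every periodic group of automorphisms
of a Chernikov group, and every locally finite $p$-group with no infinite
elementary abelian subgroup.

\begin{Lem} \label{L:primes}
$O_{p}(L) = 1$ for all but finitely many primes $p$.
\end{Lem}

\begin{proof}
Suppose that $p_{0} < p_{1} < \cdots$ and $1 \neq b_{k} \in O_{p_{k}}(L)$. For
$z \in L$, let $e_{k}(z)$ be the product of the $p$-parts of $z$ over the
primes $p > p_{k}$. On the elements of order at most $n$, the function
$e_{k}$ agrees with a power map. So by Lemma \ref{L:limit}, there exist
$z_{k} \in L$ with $z_{k} = b_{k} e_{k}(z_{k+1})$ for all $k$.

Modulo $\rho(L)$, the order of $z_{k}$ involves only primes greater than
$p_{k}$, and hence $z_{k} \equiv z_{k+1}$. It follows that every $z_{k}$ lies
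in $\rho(L)$. But then the $p_{k}$-part of $z_{0}$ is $b_{k}$ for every $k$,
which is impossible.
\end{proof}

\begin{Lem} \label{L:chern}
For each prime $p$, the group $O_{p}(L/\rho(L))$ is Chernikov.
\end{Lem}

\begin{proof}
We work in the tame group $\bar{L} = L/O_{p}(L)$. Let $V$ be the image of
$\rho(L)$, which is a $p'$-group, and let $K/V = O_{p}(\bar{L}/V)$. Then
$C_{K}(V)$ is a locally nilpotent normal subgroup of $\bar{L}$, and so has no
nontrivial $p$-elements.

Suppose that $K/V$ is not Chernikov. Then it has an infinite elementary
abelian subgroup. Using an increasing chain of Sylow subgroups of finite
subgroups, we can lift this to an infinite elementary abelian $p$-subgroup
$B \leqslant K$. The group $B$ acts faithfully on $V$.

We shall define finite subgroups $1 = B_{0} < B_{1} < \cdots$ of $B$ such
that the groups $V_{n} = C_{V}(B_{n})$ strictly decrease, and $B$ induces an
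infinite group on each $V_{n}$. Given $B_{n}$, choose $E \leqslant B$ of order
$p^{2}$ acting faithfully on $V_{n}$. By coprime action, $V_{n}$ is generated
by the proper subgroups $C_{V_{n}}(b)$, where $1 \neq b \in E$. So $B$ induces
an infinite group on one of them, and we let
$B_{n+1} = \langle B_{n}, b \rangle$ for a corresponding $b$.

Apply Lemma \ref{L:sylow} to $Y = V \rtimes \bigcup_{n} B_{n}$. After
conjugating, we can suppose that the resulting group $F$ lies in some
$B_{n}$. Let $v \in V_{n} \smallsetminus V_{n+1}$. Then $B_{n+1}$ and
$B_{n+1}^{v}$ both contain $F$, but the group which they generate meets $V$
nontrivially. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $D$ be given by Proposition \ref{P:red}, let $L = Q/D$, and let
$R/D = \rho(L)$. Then (1) holds, and (2) follows from Lemma \ref{L:primes}.

Let $\bar{L} = Q/R$ and $E = \rho(\bar{L})$. By Lemma \ref{L:chern} and by
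Lemma \ref{L:primes} for $\bar{L}$, the group $E$ is Chernikov. Let
$K = C_{\bar{L}}(E)$. Then $\bar{L}/K$ is Chernikov. For each prime $p$, the
preimage of $O_{p}(K/Z(E))$ is a locally nilpotent normal subgroup of
$\bar{L}$, and so lies in $E \cap K = Z(E)$. By Proposition \ref{P:rad},
$K/Z(E)$ meets every locally soluble normal subgroup of the tame group
$\bar{L}/Z(E)$ trivially. So by Proposition \ref{P:sol}, $K/Z(E)$ is finite.
Hence $\bar{L}$ is Chernikov, which proves (3).

Finally, $Q$ is virtually locally soluble by Proposition \ref{P:sol}; and if
$Q$ is simple, then it is finite by Lemma \ref{L:H} and Theorem \ref{T:H}(1).
\end{proof}

\end{document}
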